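\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ex}{\mathrm{ex}}

\title{Subdivisions of a large clique in monotone graph classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, up to constant factors, only one obstruction can prevent a graph of average degree $d\ge Ct$ from containing a subdivision of $K_t$. It is a subgraph of average degree $\Omega(d)$ with vertex weights certifying that there is no room for the paths. This determines the order of the largest clique subdivision forced in any monotone class of graphs, whenever that order is at most linear in $d$. In particular, it characterizes the classes in which the conclusion of Mader's conjecture on $C_4$-free graphs holds. The theorems of Bollob\'as--Thomason, Koml\'os--Szemer\'edi and Liu--Montgomery are special cases.

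For graphs avoiding an arbitrary bipartite graph, we come within a factor of $\sqrt{\log\log d}$ of the bound predicted by the Tur\'an exponent. We also show that having $O(n^{3/2})$ edges in every $n$-vertex subgraph does not force a clique subdivision of linear order.
\end{abstract}

\section{Introduction}
We write $TK_t$ for any graph obtained from $K_t$ by replacing its edges with internally disjoint paths, and call the $t$ original vertices its \emph{core} vertices. Let $\sigma(G)$ be the largest $t$ such that $G$ contains a $TK_t$. The basic result on this parameter is due to Bollob\'as and Thomason~\cite{BT} and to Koml\'os and Szemer\'edi~\cite{KS2}.

\begin{theorem}\label{btks}
If $G$ has average degree $d$, then $\sigma(G)=\Omega(\sqrt d)$.
\end{theorem}

The graph $K_{d,d}$ has too few vertices to do better~\cite{J}. Mader~\cite{M} conjectured that $\sigma(G)=\Omega(d)$ once $C_4$ is forbidden. K\"uhn and Osthus~\cite{KO} came within a polylogarithmic factor, and Balogh, Liu and Sharifzadeh~\cite{BLS} obtained the linear bound with $C_6$ in place of $C_4$. Liu and Montgomery~\cite{LM} then proved the conjecture, and more generally that $\sigma(G)=\Omega(d^{s/(2s-2)})$ for $K_{s,s'}$-free graphs with $s'\ge s\ge2$.

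Liu and Montgomery also looked for a single statement behind their theorem and Theorem~\ref{btks}. Their candidate used what is now called the \emph{crux}: the least order $N$ of a subgraph with average degree at least $\alpha d$, for a small constant $\alpha$. Following work of Im, Kim, Kim and Liu~\cite{IKKL}, Yang and Yang~\cite{YY} proved that
\begin{equation}\label{crux}
\sigma(G)=\Omega\big(\min\{d,\sqrt{N/\log N}\}\big).
\end{equation}
An example in~\cite{LM} shows that the logarithm is necessary. Because of it, \eqref{crux} implies neither Theorem~\ref{btks} nor Mader's conjecture.

We give a criterion that loses only constant factors. It takes into account both the number of available vertices and the lengths that the paths must have.

\medskip
\noindent\textbf{$k$-barrier:} Let $Y$ be a graph with non-negative vertex weights. A vertex $x$ is \emph{near} a vertex $v$ if there is a path from $v$ to $x$ whose internal vertices, not counting the one next to $x$, have total weight less than $1$. We call $Y$ a \emph{$k$-barrier} if it is bipartite and has a weighting such that
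\begin{itemize}
\item the total weight is at most $k$, and
\item for every vertex $v$, at most $k$ vertices are near $v$.
\end{itemize}

A bipartite graph on at most $k$ vertices is a $k$-barrier, with all weights zero. So is a bipartite graph on at most $kr$ vertices whose balls of radius $r+1$ have at most $k$ vertices, with all weights $1/r$. These are the two kinds of space constraint seen in the examples of~\cite{J} and~\cite{LM}. Our main result says that barriers account for all examples.

\begin{theorem}\label{main}
There is a constant $C$ such that the following hold for every positive integer $t$.
\begin{enumerate}[(i)]
\item A $t^2$-barrier contains no $TK_{8t}$.
\item If $d\ge Ct$, then every graph of average degree at least $d$ contains either a $TK_t$, or a $Ct^2$-barrier of average degree at least $d/10^4$.
\end{enumerate}
\end{theorem}

Some condition like $d\ge Ct$ is needed, as a $d$-regular graph has no $TK_{d+2}$. A class $\cG$ of graphs is \emph{monotone} if it is closed under taking subgraphs. Let $\sigma_\cG(d)$ be the minimum of $\sigma(G)$ over graphs in $\cG$ of average degree at least $d$. Let $\beta_\cG(d)$ be the least integer $k$ such that one of these graphs is a $k$-barrier. Applying part~(ii) with $t=\sigma(G)+1$ and part~(i) with $t=\lceil\sqrt{\beta_\cG(d)}\rceil$ gives the following.

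\begin{cor}\label{classes}
There is an absolute constant $c>0$ such that every monotone class $\cG$ satisfies
$$c\min\Big\{d,\sqrt{\beta_\cG(d/10^4)}\Big\}\le\sigma_\cG(d)\le16\sqrt{\beta_\cG(d)}.$$
In particular, $\sigma_\cG(d)=\Omega(d)$ if and only if $\beta_\cG(d)=\Omega(d^2)$.
\end{cor}

For applications it is convenient to have a form without weights.

\begin{theorem}\label{balls}
There is an absolute constant $c>0$ with the following property. Let $G$ have average degree $d$, and let $r\ge1$ be an integer. If every subgraph of $G$ with average degree at least $d/10^5$ has a ball of radius $r$ with at least $N$ vertices, then
$$\sigma(G)\ge c\min\big\{d,\sqrt{N/r}\big\}.$$
\end{theorem}

The case $r=1$ gives Theorem~\ref{btks}, the case $r=2$ gives the theorem of Liu and Montgomery, and $r=\lceil\log_2N\rceil$ gives~\eqref{crux} with a smaller $\alpha$ than in~\cite{YY}. We also get new bounds for other forbidden subgraphs.

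\begin{theorem}\label{Ffree}
Fix a bipartite graph $F$, and let $G$ be an $F$-free graph of large average degree $d$.
\begin{enumerate}[(i)]
\item If $\ex(n,F)=O(n^{1+\tau})$ with $1/2\le\tau<1$, then $\sigma(G)=\Omega\big(d^{1/(2\tau)}/\sqrt{\log\log d}\big)$.
\item If $s\ge2$ and all vertices on one side of $F$ have degree at most $s$, then $\sigma(G)=\Omega(d^{s/(2s-2)})$.
\end{enumerate}
\end{theorem}

If $\ex(n,F)=\Theta(n^{1+\tau})$, then bipartite subgraphs of the extremal graphs show that $d^{1/(2\tau)}$ cannot be exceeded. The bound that follows from~\eqref{crux} falls short of this by $\sqrt{\log d}$. Part~(ii) removes the loss altogether for a large family. For example, forbidding the $1$-subdivision of any fixed multigraph forces a clique subdivision of linear order.

Part~(i) uses only the edge counts of subgraphs of $G$. Our last result shows that any such argument must lose an unbounded factor.

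\begin{theorem}\label{example}
For every $\ep>0$ there are graphs $G$ of arbitrarily large average degree $d$ such that $\sigma(G)\le\ep d$, although every subgraph on $x$ vertices has at most $10x^{3/2}$ edges.
\end{theorem}

\noindent\textbf{Notation:} We write $|G|$, $e(G)$ and $d(G)$ for the order, size and average degree of $G$. The ball $B_G(v,r)$ consists of the vertices at distance at most $r$ from $v$. For $X\subseteq V(G)$, the set $\Gamma_G(X)$ consists of the vertices outside $X$ with a neighbor in $X$. Logarithms without a base are natural.

\section{Preliminaries}
We begin with the easy half of the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Suppose a $t^2$-barrier contains a $TK_{8t}$. Take $4t$ core vertices on the same side and consider the paths between them. Each has an internal vertex. Call such a path \emph{light} if its internal vertices have total weight less than $1$. At most $t^2$ paths are not light.

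Let $v$ be one of these core vertices, joined by light paths to $j$ others. Each of the $\binom j2$ paths between those $j$ vertices has an internal vertex adjacent to one of them, and this vertex is near $v$. Hence $\binom j2\le t^2$, so $j\le2t$. There are therefore at most $t^2+4t^2$ paths in all, whereas $\binom{4t}2\ge6t^2$.
\end{proof}

For part~(ii) we quote one result, which disposes of very sparse graphs. An $n$-vertex graph is an \emph{$(\ep,s)$-expander} if $|\Gamma(X)|\ge\ep|X|/\log^2(15|X|/s)$ whenever $s/2\le|X|\le n/2$. The first statement below is due to Koml\'os and Szemer\'edi~\cite{KS2} (see also~\cite[Theorem~2.2]{IKKL}), and the second is~\cite[Lemma~3.2]{IKKL}.

\begin{theorem}\label{sparse}
There are $\ep,b,n_0>0$ such that the following hold.
\begin{enumerate}[(i)]
\item For every $s\ge1$, every graph of average degree at least $d$ contains an $(\ep,s)$-expander with average degree at least $d/2$ and minimum degree at least $d/4$.
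\item If $n\ge n_0$ and $d\le\exp(\log^{1/6}n)$, then every $n$-vertex $(\ep,\ep d)$-expander with average degree at least $d/2$ and minimum degree at least $d/4$ contains a $TK_{\lfloor bd\rfloor}$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{small}
Let $d$ be large and $\de=\lfloor d/8\rfloor$. Every graph of average degree at least $d$ contains either a $TK_{\lfloor bd\rfloor}$, or a bipartite graph $G_0$ with sides $V_1,V_2$ such that $|G_0|\le\exp(\log^6d)$, $d(G_0)\ge\de$, and every vertex of $V_1$ has degree $\de$.
\end{cor}
\begin{proof}
By Theorem~\ref{sparse} we may assume that there is a subgraph of minimum degree at least $d/4$ on at most $\exp(\log^6d)$ vertices. A maximum cut in it has minimum degree at least $\de$. Let $V_1$ be the larger side, and keep exactly $\de$ edges at each of its vertices.
\end{proof}

Several ideas in the rest of the proof are borrowed. Finding an expander by maximizing a perturbed density goes back to~\cite{KS1,KS2}. Discarding blocked core vertices is as in~\cite{BLS}. Attaching stars to core vertices by consecutive shortest paths is as in~\cite{LM,YY}. The halving argument in Lemma~\ref{giant} is of the kind used in~\cite{BM}, and the weights play the role of dual variables for multicommodity flows~\cite{LR}.

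There are two main differences from earlier proofs. First, the scale at which we ask for expansion moves with the subgraph, so that our expander also contains many small dense subgraphs. Second, we never expand from an individual core vertex to the whole graph. We show once that all but a few vertices are close to each other, and arrange that the stars at all core vertices \emph{together} outnumber the exceptions.

Section~\ref{sec-red} constructs the expander, and Section~\ref{sec-main} builds the subdivision in it. Theorems~\ref{balls} and~\ref{Ffree} are derived in Section~\ref{sec-app}, and Theorem~\ref{example} is proved in Section~\ref{sec-ex}. Section~\ref{sec-con} lists what remains open.

\section{Reduction to an expander with many small dense subgraphs}\label{sec-red}
In this section and the next, $C$ is a sufficiently large integer, $d\ge Ct$ and $k=Ct^2$. Let $G$ have average degree at least $d$, and assume that
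\begin{equation}\label{nobar}
\text{no subgraph of $G$ with average degree at least $d/10^4$ is a $k$-barrier.}
\end{equation}
We must find a $TK_t$. As $t\le bd$, we may take $G_0$, $V_1$, $V_2$ and $\de$ from Corollary~\ref{small}. Note that $\de/1000\ge d/10^4$. Every bipartite graph on at most $k$ vertices is a $k$-barrier, so
\begin{equation}\label{thin}
\text{if $Y\subseteq G_0$ and $|Y|\le\max\{k,\de/1000\}$, then $d(Y)<\de/1000$.}
\end{equation}

\begin{lemma}\label{expander}
There are an $n$-vertex graph $H\subseteq G_0$, an integer $N$ with $k<N\le n$, and edge-disjoint subgraphs $J_1,\dots,J_p$ of $H$ such that, with $\eta=1/(16\log_2^2(2+n/N))$,
\begin{enumerate}[(i)]
\item $|\Gamma_H(X)|\ge\eta|X|$ whenever $|X|\le n/2$;
\item $d(J_i)\ge\de/2$ and $|J_i|\le2N$ for every $i$;
\item $\sum_ie(J_i)\ge\eta\de n/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $Y\subseteq G_0$, let $\nu(Y)$ be the least order of a subgraph of $Y$ with average degree at least $\de/2$, or $\infty$ if there is none. Put $\kappa(Y)=|Y|/\nu(Y)$ and
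$$\psi(x)=1+\frac1{\log_2(2+x)}.$$
The function $\psi$ is decreasing on $[0,\infty)$, with values in $(1,2]$. Choose $H\subseteq G_0$ maximizing $d(H)\psi(\kappa(H))$. Then $d(H)\ge\de/2$, so $N:=\nu(H)\le n$, and $N>k$ by~\eqref{thin}.

For $x\ge1$ we have $(2+x)/(2+3x/4)\ge12/11>2^{1/8}$, and hence
$$\frac{\psi(3x/4)}{\psi(x)}\ge1+\frac1{16\log_2^2(2+x)}.$$
Every $Y\subseteq H$ has $\nu(Y)\ge N$. The choice of $H$ therefore gives $d(Y)\le d(H)$, and
\begin{equation}\label{drop}
d(Y)\le\frac{d(H)}{1+\eta}\qquad\text{if }|Y|\le3n/4\text{ or }\nu(Y)\ge4N/3.
\end{equation}
If $X$ violates (i), then $X'=X\cup\Gamma_H(X)$ has fewer than $(1+\eta)|X|\le3n/4$ vertices. By~\eqref{drop},
$$2e(H)\le2e(H[X'])+2e(H-X)<d(H)|X|+d(H)(n-|X|),$$
which is absurd.

Finally, take a maximal family of edge-disjoint subgraphs satisfying (ii). Deleting their edges from $H$ leaves a spanning subgraph $Y$ with $\nu(Y)>2N$. By~\eqref{drop}, at least $e(H)\eta/(1+\eta)\ge\eta\de n/8$ edges were deleted.
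\end{proof}

Let $J=\bigcup_iJ_i$ and $m=e(J)$. For $X\subseteq V(H)$, define the \emph{volume} $\vol(X)=\sum_{v\in X}\deg_J(v)$. We use the following parameters:
$$r=\min\Big\{\frac Nk,\log_2n\Big\},\quad q=t^2r,\quad K=\frac n{kr},\quad M=\lceil\log C\rceil\lceil\log_2(2+K)\rceil^2,\quad D=\lceil rM^7\rceil.$$
Thus $r\ge1$, $K\ge n/N\ge1$ and $n=CKq$. As $C$ is large, $M$ exceeds any absolute constant that we need, and
\begin{equation}\label{sizes}
qM^{10}\le n\le qe^M,\qquad D\le d^{1/100}.
\end{equation}
The last inequality holds because $C\le d$ and $\log n\le\log^6d$, so that $D$ is polylogarithmic in $d$. Lemma~\ref{expander} gives
\begin{equation}\label{facts}
|\Gamma_H(X)|\ge\frac{|X|}M\ \text{ for }|X|\le\frac n2,\qquad m\ge\frac{\de n}M,\qquad |J|\le\sum_i|J_i|\le\frac{4m}\de.
\end{equation}

Vertices of $V_2$ may have very large degree. The next lemma lets us spend a bounded number of them on each path.

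\begin{lemma}\label{few}
If $|Q|\le20t^2$, then $\vol(Q)\le m/100$.
\end{lemma}
\begin{proof}
Fix $i$ and work in $J_i$. By~\eqref{thin}, $|J_i|>k$, so $e(J_i)\ge\de|J_i|/4>\de k/4$. The degrees of the vertices of $Q\cap V_1$ add up to at most $20\de t^2\le e(J_i)/250$.

Let $Q'=Q\cap V_2\cap V(J_i)$ and $A=V_1\cap V(J_i)$, and suppose that $f>0$ edges of $J_i$ meet $Q'$. We have $|A|\ge e(J_i)/\de>k/4\ge|Q'|$. Add to $Q'$ the $|Q'|$ vertices of $A$ with the most neighbors in $Q'$. This gives a subgraph on at most $k$ vertices with average degree at least $f/|A|$. By~\eqref{thin}, $f<\de|A|/1000\le e(J_i)/250$. Summing the two bounds over $i$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{main}(ii)}\label{sec-main}

\subsection{Choosing core vertices and their branches}
A \emph{branch} at a vertex $u\in V_1$ consists of a path in $J$ from $u$ to a vertex $x\in V_2$, called its \emph{end}, and a set of $D$ neighbors of $x$, called its \emph{exterior}. Exteriors lie in $V_1$ and are allowed to meet paths.

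\begin{lemma}\label{branches}
There are $2t$ core vertices, with $4t$ branches at each, such that
\begin{enumerate}[(i)]
\item the paths are pairwise disjoint, except that paths at the same core vertex share that vertex;
\item the exteriors are pairwise disjoint;
\item the set $Z$ of all vertices on the paths satisfies $|Z|\le8qM$ and $\vol(Z)\le m/50$.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose the core vertices one at a time. Besides (i) and (ii), we maintain that
\begin{enumerate}[(a)]
\item every path has at most $rM$ vertices, and
\item for each core vertex, the vertices of $V_2$ that are internal on its paths have volume at most $80\de tD$.
\end{enumerate}
At any stage, let $Z$ and $U$ be the unions of the paths and of the exteriors chosen so far. Then $|Z|\le8qM$. We bound the volume in $V_1$ by the degree $\de$, use (b) for the internal vertices in $V_2$, and apply Lemma~\ref{few} to the at most $8t^2$ ends. With~\eqref{sizes} and~\eqref{facts}, this gives
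$$\vol(Z\cup U)\le\de(8qM+8t^2D)+160\de t^2D+\frac m{100}\le\frac m{50}.$$
So (iii) will hold at the end, and it remains to construct the next core vertex.

Starting from $J-(Z\cup U)$, repeatedly delete any vertex $v$ whose current degree is less than $(\deg_J(v)+\de)/10$. By~\eqref{facts}, this removes at most $(2m+\de|J|)/10\le0.6m$ edges. We are left with a non-empty graph $Y$ in which
$$\deg_Y(v)\ge\frac{\deg_J(v)+\de}{10}\quad\text{for every }v\in V(Y).$$
Choose any $u\in V_1\cap V(Y)$. We build its branches $(P_1,E_1),\dots,(P_{4t},E_{4t})$ inside $Y$, in order.

Let $E$ be the union of the exteriors built at $u$ so far. Call $x\in V_2\cap V(Y)$ \emph{full} if it has fewer than $D$ neighbors in $Y$ outside $E$. A full vertex stays full as $E$ grows. Since $D\le\de/20$, it sends at least half of its edges in $Y$ to $E$. At most $4\de tD$ edges meet $E$, so the degrees in $Y$ of the full vertices add up to at most $8\de tD$. Consequently,
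\begin{equation}\label{full}
\text{there are at most $80tD$ full vertices, and their volume is at most $80\de tD$.}
\end{equation}

At step $j$, let $Y_j$ be obtained from $Y$ by deleting the vertices of $P_1,\dots,P_{j-1}$ other than $u$. Let $P_j$ be a shortest path in $Y_j$ from $u$ to a vertex of $V_2$ that is not full. Let $E_j$ consist of $D$ neighbors in $Y$ of that vertex outside $E$. All internal vertices of $P_j$ in $V_2$ are full, so (b) follows from~\eqref{full}. We must show that $P_j$ exists and satisfies (a).

Put $S_i=B_{Y_j}(u,i)$. Each earlier path $P_h$ is a shortest path in $Y_h\supseteq Y_j$. So only the first $i+1$ vertices after $u$ on $P_h$ can have a neighbor in $S_i$. Hence
\begin{equation}\label{consec}
|S_{i+1}|\ge|S_i\cup\Gamma_Y(S_i)|-4t(i+1).
\end{equation}
In particular, $|S_1|\ge\de/10-4t\ge2t$.

Suppose that $i\ge1$ and every vertex of $S_i\cap V_2$ is full. Each vertex of $S_i\cap V_1$ other than $u$ is then adjacent to a full vertex. By~\eqref{full},
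$$|S_i|\le1+80tD+4tD+80tD^2\le200tD^2.$$
Considering the cases $t\le\sqrt d$ and $t>\sqrt d$, we see from~\eqref{sizes} that $10|S_i|\le\max\{k,\de/1000\}$. The set $S_i\cup\Gamma_Y(S_i)$ spans at least $\de|S_i|/20$ edges, so by~\eqref{thin} it has at least $10|S_i|$ vertices. If $|S_i|\ge2^it$, then~\eqref{consec} gives $|S_{i+1}|\ge2^{i+1}t$.

By induction, $2^it\le|S_i|\le200tD^2$ for as long as all vertices of $S_i\cap V_2$ are full. Thus $P_j$ exists and has at most $10+2\log_2D\le rM$ vertices.
\end{proof}

\subsection{Connecting core vertices}
Fix the branches and the set $Z$ from Lemma~\ref{branches}. Call a path in $H-Z$ \emph{cheap} if it has at most $rM^4$ vertices and, after at most $8$ of them are set aside, the others have volume at most $m/(100t^2)$.

\begin{lemma}\label{giant}
Let $W$ be the union of the vertex sets of at most $2t^2$ cheap paths. Then there is a set $S$ of more than $n-7qM^6$ vertices of $H':=H-(Z\cup W)$, any two of which are joined by a cheap path in $H'$.
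\end{lemma}
\begin{proof}
By Lemma~\ref{few}, $\vol(W)\le m/50+m/100$. Hence
$$\vol(Z\cup W)\le m/10\qquad\text{and}\qquad|Z\cup W|\le qM^5.$$
Call a path in $H'$ a \emph{spoke} if it has at most $8r$ vertices and, after at most $4$ of them are set aside, the others have volume at most $4m/k$.

\medskip
\noindent\textbf{Stage 1:} There is a set $T\subseteq V(H')$ with $|T|\le2^rK$ such that at least $n/(2M)$ vertices are joined to $T$ by spokes.

\medskip
If $r=\log_2n$, take $T=V(H')$ and use paths with one vertex. Otherwise $r=N/k$. Start with $T=A=\emptyset$. Suppose that for some $i$, the graph $Y=J_i-(Z\cup W\cup A)$ has average degree at least $\de/1000$. Give each $v\in V(Y)$ the weight
$$\frac{k\deg_J(v)}{4m}+\frac k{2|J_i|}.$$
The total weight is at most $k$. By~\eqref{nobar}, some $y\in V(Y)$ has more than $k$ vertices near it in $Y$. Add $y$ to $T$, add those vertices to $A$, and repeat. The process stops with $|T|\le n/k=rK\le2^rK$.

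A set of weight less than $1$ has fewer than $2|J_i|/k\le4r$ vertices, and volume less than $4m/k$. So each vertex of $A$ is joined to $T$ by a path consisting of such a set and at most three more vertices. It follows that every vertex of $A\cup\Gamma_{H'}(A)$ is joined to $T$ by a spoke.

When the process stops, at most $\sum_i\de|J_i|/2000\le m/500$ edges of $J$ avoid $Z\cup W\cup A$. Thus at least $m/2$ edges of $J$ lie in $H'$ and meet $A$. These edges have at least $m/(2\de)\ge n/(2M)$ distinct endpoints in $V_1$, all lying in $A\cup\Gamma_{H'}(A)$.

\medskip
\noindent\textbf{Stage 2:} A single vertex of $T$ reaches almost everything.

\medskip
Let $R$ be the set of vertices with degree in $J$ greater than $m/(qM^5)$, so that $|R|\le2qM^5$. Put $H''=H'-R$, $s=6qM^6$ and $\lambda=3M^2$. The graph $H''$ omits at most $3qM^5$ vertices of $H$. By~\eqref{facts}, every $X\subseteq V(H'')$ with $s\le|X|\le n/2$ satisfies $|\Gamma_{H''}(X)|\ge|X|/(2M)$. Since $s(1+1/(2M))^\lambda\ge se^M>n$, we obtain:
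\begin{equation}\label{grow}
\text{if $|X|\ge s$, then more than $n/2$ vertices are within distance $\lambda$ of $X$ in $H''$.}
\end{equation}

For $T'\subseteq T$, let $X_0(T')$ be the set of vertices of $H''$ joined to $T'$ by a spoke. Let $X_j(T')$ be the set of vertices within distance $j\lambda$ of $X_0(T')$ in $H''$. By Stage~1, $|X_0(T)|\ge n/(2M)-|R|\ge s$, and so $|X_1(T)|>n/2$.

Suppose that $|X_j(T')|>n/2$ and $|T'|\ge2$. Split $T'$ as evenly as possible into two parts. One part $T''$ has $|X_j(T'')|>n/4\ge s$, and then $|X_{j+1}(T'')|>n/2$ by~\eqref{grow}. Iterating, we find $y\in T$ and $j\le1+\lceil\log_2|T|\rceil$ with $|X_j(\{y\})|>n/2$.

Let $S=X_{j+1}(\{y\})$. The vertices of $H''$ outside $S$ are at distance more than $\lambda$ from $X_j(\{y\})$. By~\eqref{grow}, there are fewer than $s$ of them. Hence $|S|>n-7qM^6$.

We have $j+1\le3+r+\log_2K\le rM$. So any two vertices of $S$ are joined by a walk in $H'$ made of two spokes and at most $6rM^3$ vertices outside $R$. This walk has at most $16r+6rM^3\le rM^4$ vertices. After at most $8$ are set aside, the others have volume at most
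$$\frac{8m}k+6rM^3\cdot\frac m{qM^5}\le\frac m{100t^2}.$$
It therefore contains a cheap path with the same endpoints.
\end{proof}

\noindent\textbf{Greedy Algorithm:} A \emph{link} between two core vertices consists of a branch at each of them and a cheap path between the two exteriors. Choose a maximal family of links such that the cheap paths are pairwise disjoint, no branch is used twice, and no pair of core vertices is linked twice. There are at most $\binom{2t}2\le2t^2$ links. Apply Lemma~\ref{giant} to the vertex set $W$ of their cheap paths, obtaining $S$.

The exteriors are disjoint and have size $D\ge rM^7$. So at most $7qM^6/D<t^2$ of them miss $S$. Call a core vertex \emph{bad} if at least $2t$ of its exteriors miss $S$. At most $t/2$ core vertices are bad.

Any other core vertex has used fewer than $2t$ of its $4t$ branches, so it has an unused branch whose exterior meets $S$. By Lemma~\ref{giant} and maximality, any two such core vertices are already linked. Each link, together with the paths of its two branches, gives a path between its core vertices. These paths are internally disjoint and have no core vertex in their interiors. Any $t$ core vertices that are not bad therefore form the core of a $TK_t$. This proves Theorem~\ref{main}.\qed

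\section{Proofs of Theorems~\ref{balls} and~\ref{Ffree}}\label{sec-app}

\begin{proof}[Proof of Theorem~\ref{balls}]
Let $t=\sigma(G)+1\le2\sigma(G)$ and $k=Ct^2$. We may assume that $d\ge Ct$. By Theorem~\ref{main}, $G$ contains a $k$-barrier $Y$ with $d(Y)\ge d/10^4$. Let $Q$ be the set of its vertices of weight at least $1/r$, so that $|Q|\le kr$.

Suppose first that $Y-Q$ contains at least half of the edges of $Y$. Then $d(Y-Q)\ge d/10^5$. Every vertex in a ball of radius $r$ in $Y-Q$ is near the center of that ball, so $N\le k$.

Otherwise, at least $d(Y)|Y|/4$ edges meet $Q$. If $|Y|\le2|Q|$, then $N\le2kr$. If not, add to $Q$ a uniformly random set of $|Q|$ other vertices of $Y$. Each edge meeting $Q$ lies in the resulting set with probability at least $|Q|/|Y|$. So some subgraph on $2|Q|$ vertices has average degree at least $d(Y)/4\ge d/10^5$, and again $N\le2kr$.

In all cases $N\le8Cr\sigma(G)^2$.
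\end{proof}

To recover~\eqref{crux}, take $\alpha=1/(4\cdot10^5)$. A subgraph of average degree at least $d/10^5$ contains one of minimum degree at least $2\alpha d$. In the latter, if $|B(v,i+1)|\le2|B(v,i)|$, then $B(v,i+1)$ induces average degree at least $\alpha d$. So balls double in size until they are as large as the crux $N$, which takes at most $\lceil\log_2N\rceil$ steps.

\begin{proof}[Proof of Theorem~\ref{Ffree}]
Every subgraph of average degree at least $d/10^5$ contains a bipartite graph $Y$ of minimum degree $\de\ge d/10^6$. Fix $v\in V(Y)$. By Theorem~\ref{balls}, it suffices to show that the balls around $v$ grow quickly.

(i) Suppose that $\ex(n,F)\le an^{1+\tau}$. Put $N=(\de/2a)^{1/\tau}$ and $x_i=|B_Y(v,i)|$. The ball of radius $i+1$ spans at least $\de x_i/2$ edges, so $x_{i+1}^{1+\tau}\ge N^\tau x_i$. Equivalently,
$$N/x_{i+1}\le(N/x_i)^{1/(1+\tau)}.$$
Hence $x_r\ge N/2=\Omega(d^{1/\tau})$ for some $r=O(\log\log d)$, and $r$ can be chosen to depend only on $d$ and $F$.

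(ii) We use dependent random choice as in~\cite{AKS}. Let $f=|F|+s$. Take a set $X$ of $x=\lfloor\de/(2f)\rfloor$ neighbors of $v$, and put $y=|\Gamma_Y(X)|$. Choose $s-1$ vertices of $\Gamma_Y(X)$ uniformly and independently, and let $U$ be their common neighborhood in $X$. Then $\bE|U|\ge x(\de/y)^{s-1}$. The expected number of $s$-subsets of $U$ with fewer than $f$ common neighbors is at most
$$x^s(f/y)^{s-1}\le\tfrac12x(\de/y)^{s-1}.$$
Deleting a vertex from each of them, we find a set of at least $\frac12x(\de/y)^{s-1}$ vertices in which every $s$-subset has at least $f$ common neighbors.

If this set had at least $f$ vertices, we could embed $F$ by placing the side of unrestricted degree in it and adding the other vertices greedily. Hence $x(\de/y)^{s-1}<2f$. This gives $|B_Y(v,2)|\ge y=\Omega(d^{s/(s-1)})$.
\end{proof}

\section{Proof of Theorem~\ref{example}}\label{sec-ex}
We construct a barrier from a product measure with doubly exponential tails. Such measures were used by Andoni, Croitoru and P\u atra\c scu~\cite{ACP} in lower bounds for nearest neighbor search. We need the following case of an inequality of Ricard and Xu~\cite{RX}: for $1<p\le2$ and every real function $f$ on a finite probability space,
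\begin{equation}\label{rx}
\|f\|_p^2\ge(\bE f)^2+(p-1)\|f-\bE f\|_p^2.
\end{equation}

Fix a large integer $r$. Put $h=2r+1$, $\Omega=\{0,1,\dots,h\}$ and $a_j=10^{-10^j}$. Define a symmetric probability distribution $\pi$ on $\Omega^2$ by setting $\pi(j,j-1)=\pi(j-1,j)=a_j$ for $1\le j\le h$ and placing the remaining mass on $(0,0)$. Its marginal $\mu$ satisfies $a_j\le\mu(j)\le2a_j$ for $j\ge1$.

\begin{lemma}\label{hyper}
Let $\ell\ge1$, and let $(\xi,\xi')$ have the product distribution $\pi^\ell$ on $\Omega^\ell\times\Omega^\ell$. Then
$$\bE f(\xi)g(\xi')\le\|f\|_{4/3}\|g\|_{4/3}$$
for all $f,g:\Omega^\ell\to[0,\infty)$, where the norms are taken with respect to $\mu^\ell$.
\end{lemma}
\begin{proof}
Write $\|\cdot\|$ for $\|\cdot\|_{4/3}$, and first let $\ell=1$. If a real function $u$ has mean $0$ and norm $1$, then $|u(j)|\le\mu(j)^{-3/4}$ for $j\ge1$, and so
$$|u(0)|\le\frac1{\mu(0)}\sum_{j\ge1}\mu(j)^{1/4}\le\frac1{100}.$$
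For two such functions $u,u'$ it follows that
$$|\bE u(\xi)u'(\xi')|\le10^{-4}+\frac{2a_1^{1/4}}{100}+2\sum_{j\ge2}a_j^{1/4}a_{j-1}^{-3/4}<\frac13.$$
By the Cauchy--Schwarz inequality and~\eqref{rx},
$$\bE f(\xi)g(\xi')\le\bE f\,\bE g+\tfrac13\|f-\bE f\|\,\|g-\bE g\|\le\|f\|\,\|g\|.$$
For larger $\ell$, condition on the first coordinates of $\xi$ and $\xi'$ and use induction. Then apply the case $\ell=1$ to the functions $j\mapsto\|f(j,\cdot)\|$ and $j\mapsto\|g(j,\cdot)\|$.
\end{proof}

Choose $\ell$ with $(1-\mu(h))^\ell\le1/10$. Let $n$ be large and such that all the numbers $\mu^\ell(\omega)n$ are integers. For each $\omega\in\Omega^\ell$, take $\mu^\ell(\omega)n$ vertices of \emph{type} $\omega$. Join two vertices of types $\omega$ and $\omega'$, independently of all other pairs, with probability
$$\frac{\pi^\ell(\omega,\omega')}{\mu^\ell(\omega)\mu^\ell(\omega')\sqrt n}.$$
This is at most $L/\sqrt n$, where $L$ does not depend on $n$.

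Let $X$ be a set of $x$ vertices, and let $f(\omega)$ be the proportion of the vertices of type $\omega$ that lie in $X$. By Lemma~\ref{hyper}, the expected number $\theta$ of edges in $X$ satisfies
$$\theta\le\tfrac12n^{3/2}\|f\|_{4/3}^2\le\tfrac12n^{3/2}(\bE f)^{3/2}=\tfrac12x^{3/2}.$$
Also $\theta\le Lx^2/\sqrt n$. By Chernoff's bound, $X$ spans at least $y=10x^{3/2}$ edges with probability at most $(e\theta/y)^y$. This is at most $n^{-3x}$: use the first bound on $\theta$ if $x\ge\log^2n$, and the second otherwise. So with high probability every set of $x$ vertices spans at most $10x^{3/2}$ edges, for all $x$.

Now keep only the vertices whose type has a coordinate equal to $h$. In expectation at least $(0.4-o(1))n^{3/2}$ edges remain, so with high probability at least $n^{3/2}/3$ do. Let $G$ be a bipartite subgraph containing at least half of them. Its average degree $d$ is at least $\sqrt n/3$.

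Give every vertex of $G$ the weight $1/r$, so that the total weight is at most $n/r$. Let $v$ be a vertex, and suppose that coordinate $i$ of its type equals $h$. Every vertex near $v$ is at distance at most $r+1$ from $v$. Each coordinate changes by at most $1$ along an edge, so the type of such a vertex has coordinate $i$ at least $r$. There are at most $4a_rn\le n/r$ vertices with this property. Thus $G$ is an $(n/r)$-barrier, and Theorem~\ref{main}(i) gives
$$\sigma(G)\le16\sqrt{n/r}\le48d/\sqrt r.$$
Taking $r\ge(48/\ep)^2$ completes the proof.\qed

\section{Concluding Remarks}\label{sec-con}
If $G$ has maximum degree at most $Ad$, then the weights in Theorem~\ref{main}(ii) can be taken equal, at the cost of constants depending on $A$. Indeed, let $Y$ be the $k$-barrier obtained there, and put $r=\lfloor|Y|/(4\cdot10^4Ak)\rfloor$. If $r=0$, then $|Y|=O(Ak)$ and zero weights will do. Otherwise, the vertices of weight at least $1/r$ meet at most half of the edges of $Y$. Deleting them and raising all other weights to $1/r$ gives an $O(Ak)$-barrier.

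Theorem~\ref{example} concerns a condition on edge counts, not a single forbidden graph. We do not know whether the factor $\sqrt{\log\log d}$ in Theorem~\ref{Ffree}(i) can be removed for every $F$. By Corollary~\ref{classes}, when $\tau=1/2$ this asks whether $\ex(n,F)=O(n^{3/2})$ rules out $F$-free $o(d^2)$-barriers of average degree $d$.

Finally, our results concern orders of magnitude only. They do not address the conjecture, stated in~\cite{Mo}, that the average degree needed to force a $TK_t$ in general graphs is $(9/64+o(1))t^2$. Nor do they give the best constant in Mader's conjecture.

\begin{thebibliography}{99}
\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov, Tur\'an numbers of bipartite graphs and related Ramsey-type questions. {\em Combin. Probab. Comput.}, 12, (2003), 477--494.

\bibitem{ACP} A.~Andoni, D.~Croitoru and M.~P\u atra\c scu, Hardness of nearest neighbor under L-infinity. {\em Proc. 49th IEEE Symposium on Foundations of Computer Science}, (2008), 424--433.

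\bibitem{BLS} J.~Balogh, H.~Liu and M.~Sharifzadeh, Subdivisions of a large clique in $C_6$-free graphs. {\em J. Combin. Theory Ser. B}, 112, (2015), 18--35.

\bibitem{BT} B.~Bollob\'as and A.~Thomason, Proof of a conjecture of Mader, Erd\H{o}s and Hajnal on topological complete subgraphs. {\em European J. Combin.}, 19, (1998), 883--887.

\bibitem{BM} M.~Buci\'c and R.~Montgomery, Towards the Erd\H{o}s--Gallai cycle decomposition conjecture. {\em Adv. Math.}, 437, (2024), 109434.

\bibitem{IKKL} S.~Im, J.~Kim, Y.~Kim and H.~Liu, Crux, space constraints and subdivisions. {\em J. Combin. Theory Ser. B}, 170, (2025), 82--127; arXiv:2207.06653.

\bibitem{J} H.~A.~Jung, Eine Verallgemeinerung des $n$-fachen Zusammenhangs f\"ur Graphen. {\em Math. Ann.}, 187, (1970), 95--103.

\bibitem{KS1} J.~Koml\'os and E.~Szemer\'edi, Topological cliques in graphs. {\em Combin. Probab. Comput.}, 3, (1994), 247--256.

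\bibitem{KS2} J.~Koml\'os and E.~Szemer\'edi, Topological cliques in graphs II. {\em Combin. Probab. Comput.}, 5, (1996), 79--90.

\bibitem{KO} D.~K\"uhn and D.~Osthus, Large topological cliques in graphs without a 4-cycle. {\em Combin. Probab. Comput.}, 13, (2004), 93--102.

\bibitem{LR} T.~Leighton and S.~Rao, Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. {\em J. ACM}, 46, (1999), 787--832.

\bibitem{LM} H.~Liu and R.~Montgomery, A proof of Mader's conjecture on large clique subdivisions in $C_4$-free graphs. {\em J. Lond. Math. Soc.}, 95, (2017), 203--222.

\bibitem{M} W.~Mader, An extremal problem for subdivisions of $K_5^-$. {\em J. Graph Theory}, 30, (1999), 261--276.

\bibitem{Mo} R.~Montgomery, Recent progress in graph theory using expansion. {\em Proceedings of the International Congress of Mathematicians 2026}, Vol.~6, 179--198; arXiv:2607.26049.

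\bibitem{RX} \'E.~Ricard and Q.~Xu, A noncommutative martingale convexity inequality. {\em Ann. Probab.}, 44, (2016), 867--882.

\bibitem{YY} D.~Yang and F.~Yang, Embedding clique subdivisions via crux. arXiv:2405.15409.
\end{thebibliography}
\end{document}
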